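\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mainthm}{Theorem 7.2}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Gl}{\mathrm{GL}}
\newcommand{\Sl}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\jj}{\mathbf{j}}
\numberwithin{equation}{section}

\title{Wilson Loops and Their Shortest Relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a compact oriented surface and let $G$ be $\Gl(n,\C)$ or $\Sl(n,\C)$. Goldman's map sends a loop on $S$ to its Wilson loop, a function on the moduli space of flat $G$-connections. We prove that every polynomial relation among Wilson loops has size at least $e^{c\sqrt n}$, where the size counts the monomials and the distinct loops that occur. We also prove that the traces of the holonomy along any $cn$ distinct nontrivial loops can be prescribed arbitrarily. The constant $c>0$ is absolute, and nothing is assumed about the lengths of the loops or the degree of the relation. The Cayley--Hamilton theorem shows that both results are optimal up to the value of $c$. We treat the orthogonal, unitary and symplectic groups as well.
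\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Goldman \cite{G} found a Lie bracket on the vector space spanned by the set $\hat\pi$ of free homotopy classes of loops on an oriented surface. He found it by computing the Poisson brackets of the \emph{Wilson loops},
\[
f_\gamma(\rho)=\tr\,\rho(\gamma),
\]
on the moduli space $\Hom(\pi,G)/G$ of flat connections. For $G=\Gl(n,\C)$ the assignment $\gamma\mapsto f_\gamma$ is a map of Lie algebras. Chas and Sullivan \cite{CS} extended the bracket to the equivariant homology of the free loop space of a manifold. Abbaspour and Zeinalian \cite{AZ}, following \cite{CFP}, extended the map.

It is natural to ask how much is lost in passing from loops to gauge theory of rank $n$. Goldman expected his map to have a kernel, and Das and Kabiraj \cite{DK} have written down an element of it with $(2n)!$ terms. By the theorem of Procesi and Razmyslov \cite{P,R}, all polynomial relations among traces are consequences of the Cayley--Hamilton theorem. This does not say how short a relation can be, since consequences that involve long words may cancel almost completely. For $\Sl(2,\C)$ they do: Horowitz \cite{H} found arbitrarily large families of loops with the same Wilson loop. Lawton, Louder and McReynolds \cite[Conjecture 1 and Corollary 1.2]{LLM} conjectured that relations $f_\gamma=f_\lambda$ exist in every rank. The rank in which they separate a loop from all others grows with its length.

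We give bounds that do not depend on the lengths. Logarithms are to the base $2$ throughout. The main result is the following.

\begin{mainthm}
There is an absolute constant $C$ with the following property. Let $\gamma_1,\dots,\gamma_k$ be distinct nontrivial free homotopy classes on a compact oriented surface, and let $G=\Gl(n,\C)$ or $\Sl(n,\C)$.
\begin{enumerate}
\item[(i)] If $n\ge C\log(2s)\log(2sk)$, then $f_{\gamma_1},\dots,f_{\gamma_k}$ satisfy no nonzero polynomial with at most $s$ monomials.
\item[(ii)] If $n\ge Ck$, then $(f_{\gamma_1},\dots,f_{\gamma_k}):\Hom(\pi,G)\to\C^k$ is surjective.
\item[(iii)] If $n\ge C\log(2k)$, then $1,f_{\gamma_1},\dots,f_{\gamma_k}$ are linearly independent.
\end{enumerate}
\end{mainthm}

Parts (i) and (ii) are the point of the paper, and they are sharp. They show that the smallest relation in rank $n$ has size $\exp(\Theta(\sqrt n))$, and that the smallest number of loops in a relation is $\Theta(n)$. Both orders are attained by the relation among the first $n+1$ powers of a single loop (Corollary \ref{cor-sharp}).

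Part (iii) comes from the first step of the proof. For $k=2$ it disproves the conjecture of \cite{LLM}. It also shows that a nonzero element of the kernel of Goldman's map has exponentially many terms. We do not close the gap between this bound and $(2n)!$. Our constant $C$ is large, and we do not decide whether relations $f_\gamma=f_\lambda$ exist for $n=3$.

Several ideas come from elsewhere. Gr\"unbaum and Moore \cite{GM} proved that correlations of order at most six determine a rational valued function on a cyclic group up to rotation (see also \cite{Pe}). Section \ref{neck} adapts their use of the Galois symmetry of the Fourier transform. Arvind, Mukhopadhyay and Raja \cite{AMR} proved that a polynomial identity of $n\times n$ matrices, without traces, has exponentially many monomials. The matrices in section \ref{traces} are a cyclic variant of their automata. Their argument locates letters by their distance from the beginning of a word, which is not available for a loop. The halving of the number of monomials in section \ref{sparse} is a familiar device in polynomial identity testing. The analogous question about short polynomials in determinantal ideals is studied in \cite{DKW}.

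The sections are arranged as follows. Section \ref{wilson} fixes the definitions and recalls the basic example. Section \ref{interp} proves an interpolation theorem for finite sets whose bound does not involve the ambient dimension. Section \ref{neck} applies it to cyclic words in two letters. In section \ref{traces} we deduce the linear and algebraic independence of their traces, and section \ref{sparse} treats polynomials with few terms. Section \ref{main} proves the main theorem, and section \ref{unor} deals with the groups that correspond to unoriented loops. Appendix \ref{app} reduces closed surfaces to free groups.

\section{Wilson loops}\label{wilson}

Let $S$ be a compact, connected and oriented surface, possibly with boundary, and let $\pi=\pi_1(S)$. We identify $\hat\pi$ with the set of conjugacy classes of $\pi$. For $G=\Gl(n,\C)$ or $\Sl(n,\C)$, Goldman's map extends to a map of algebras,
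\[
\Psi:\C[X_\gamma \mid \gamma\in\hat\pi,\ \gamma\ne1]\to\OO(\Hom(\pi,G)/G),\qquad X_\gamma\mapsto f_\gamma .
\]

\begin{defn}
A \emph{relation} is a nonzero element of the kernel of $\Psi$. If it involves $k$ distinct loops and has $s$ monomials, its \emph{size} is $k+s$.
\end{defn}

The size ignores the coefficients, the exponents and the lengths of the loops.

\begin{exam}\label{newton}
The $(n+1)$-st elementary symmetric function of the eigenvalues of an $n\times n$ matrix is zero. Writing it in terms of power sums gives, for each $\gamma\neq1$,
\[
\sum_{m_1+2m_2+\cdots=n+1}\ \prod_i\frac{(-f_{\gamma^i})^{m_i}}{i^{m_i}m_i!}=0 .
\]
This relation involves $n+1$ loops. Its monomials are indexed by the partitions of $n+1$, so its size is $e^{O(\sqrt n)}$.
\end{exam}

The map $\Psi$ depends only on $\pi$. Our results therefore apply to flat bundles over any manifold whose fundamental group is a free group of finite rank or an orientable surface group. There they concern the degree zero part of the generalized holonomy of \cite{AZ}.

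\section{Interpolation on finite sets}\label{interp}

Let $\nu:D\to\PP^N$ be a nonconstant map from a smooth connected projective curve, and put $\deg\nu=\deg\nu^*\OO(1)$. For $q\in D$, let $\mu_q(\nu)$ be the least order of vanishing at $q$ of the pullback of a linear form that vanishes at $\nu(q)$.

\begin{defn}
The map $\nu$ is \emph{heavy} for a finite set $\Gamma\subset\PP^N$ if,
\[
\sum_{\nu(q)\in\Gamma}\mu_q(\nu)>2\deg\nu .
\]
\end{defn}

This depends only on the image curve, which we also call heavy. It says that the multiplicities of the image at the points of $\Gamma$ add up to more than twice its degree. Thus a heavy curve contains at least three points of $\Gamma$. By B\'ezout's theorem it lies on every quadric that contains its points of $\Gamma$. The absence of heavy curves means that the Seshadri constant of $\Gamma$ is at least $1/2$.

Let $\Gamma\subset\C^N\subset\PP^N$ have $k\ge2$ points, and let $K_0$ be the field generated by their coordinates. Call a tuple $x=(x_0,\dots,x_d)$ of linear forms on $\PP^N$ \emph{generic} if its coefficients are algebraically independent over $K_0$. We allow $d>N$. For $d\geq1$, a generic tuple maps $\Gamma$ bijectively onto a set $\Gamma_x\subset\PP^d$.

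\begin{prop}\label{project}
Put $\ell=\lfloor\log k\rfloor+1$ and let $x=(x_0,\dots,x_{2\ell-1})$ be generic. If $\Gamma$ has no heavy curve, then $\Gamma_x\subset\PP^{2\ell-1}$ has none.
\end{prop}

\begin{proof}
For a generic $x=(x_0,\dots,x_d)$, let $Z_x\subset\PP^d$ be the Zariski closure of the union of the heavy curves for $\Gamma_x$. Each component of $Z_x$ is the closure of the union of the heavy curves that it contains. Two generic tuples of the same length differ by an automorphism of $\C$ over $K_0$. Hence $e(d)=\dim Z_x$ depends only on $d$.

\emph{Step 1. For $d\ge\ell$ we have $Z_x\ne\PP^d$.} Since $2^\ell>k$, for large $m$,
\[
\binom{2m+\ell}{\ell}>k\binom{m-1+\ell}{\ell}.
\]
So some nonzero form of degree $2m$ in the first $\ell+1$ coordinates has multiplicity at least $m$ at each point of $\Gamma_x$. By B\'ezout's theorem it vanishes on all heavy curves.

\emph{Step 2. Forgetting a coordinate.} Let $d\ge\ell$ and let $(x,y)=(x_0,\dots,x_d,y)$ be generic. Let $pr$ be the projection of $\PP^{d+1}$ to $\PP^d$ from the point $o=(0:\dots:0:1)$. For a point $p$ and a variety $W$, let $J(p,W)$ be the closure of the union of the lines joining $p$ to the other points of $W$. We claim that:
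\begin{enumerate}
\item[(a)] $o\notin Z_{(x,y)}$;
\item[(b)] if $e(d+1)\le d-1$, then $pr$ maps each component $W$ of $Z_{(x,y)}$ birationally onto its image, and $o\notin J(p,W)$ for all $p\in\Gamma_{(x,y)}$.
\end{enumerate}
These statements hold if $o$ is replaced by a general point of $\PP^{d+1}$. For (a) this is Step 1, and for (b) it holds because $W$ has codimension at least two. They therefore hold, with center $o$, for the tuple obtained from $(x,y)$ by a very general element of $\Gl(d+2,\C)$. That tuple is again generic, so they hold for all generic tuples.

By (a), $pr$ is finite on $Z_{(x,y)}$. Composing a heavy map with $pr$ preserves its degree and does not decrease any $\mu_q$. Hence $pr(Z_{(x,y)})\subset Z_x$ and $e(d+1)\le e(d)$.

\emph{Step 3. Lifting a curve.} Suppose that the conclusion fails. Then,
\[
1\le e(2\ell-1)\le\dots\le e(\ell)\le\ell-1 ,
\]
so $1\le e(d+1)=e(d)\le d-1$ for some $d\ge\ell$. Fix a generic $x=(x_0,\dots,x_d)$. For each $y$ with $(x,y)$ generic, choose a component $W_y$ of $Z_{(x,y)}$ of dimension $e(d)$. Then $pr(W_y)$ is one of the finitely many components of $Z_x$. Take an infinite sequence of forms $y$ with algebraically independent coefficients over those of $x$ and $K_0$. Among them we find a basis $y_0,\dots,y_N$ of the linear forms on $\PP^N$ for which all the $pr(W_{y_i})$ are the same component $W$.

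Choose a heavy map $\nu:D\to W$ whose image meets the smooth locus of $W$. Let $y$ be one of the $y_i$. The map $W_y\to W$ is finite and birational, so it is an isomorphism over the smooth locus. Thus $\nu$ lifts to $\nu_y:D\to W_y$. By (a), $\nu_y^*\OO(1)=\nu^*\OO(1)$, and the last coordinate of $\nu_y$ is a section $\sigma_y$ of this line bundle.

Suppose that $\nu(q)$ is the image of $p\in\Gamma$, and let $p'\in\Gamma_{(x,y)}$ be the corresponding point. The point $\nu_y(q)$ is on the line through $o$ and $p'$, so it equals $p'$ by (b). The tangent line to the branch of $\nu_y$ at $q$ lies in $J(p',W_y)$, so it misses $o$. Hence $\mu_q(\nu_y)=\mu_q(\nu)$. It follows that the function,
\[
\frac{\sigma_y}{x_0}-\frac{y(p)}{x_0(p)},
\]
vanishes at $q$ to order at least $\mu_q(\nu)$.

Now let $\psi=(\sigma_{y_0}:\dots:\sigma_{y_N}):D\to\PP^N$, where we use $y_0,\dots,y_N$ as coordinates. For all $q$ and $p$ as above, $\psi(q)=p$. So $\psi$ is nonconstant, and $\mu_q(\psi)\ge\mu_q(\nu)$. Since $\deg\psi\le\deg\nu$, the map $\psi$ is heavy for $\Gamma$. This is a contradiction.
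\end{proof}

We use the Kawamata--Viehweg theorem \cite[Theorem 4.3.1]{L}: if $A$ is a nef and big divisor on a smooth complex projective variety $X$, then $H^i(X,K_X+A)=0$ for $i>0$. The way it is applied is standard \cite[\S5.1]{L}.

\begin{thm}\label{interpolation}
Let $\Gamma\subset\C^N$ be a set of $k$ points with no heavy curve in $\PP^N$. Then every function on $\Gamma$ is the restriction of a polynomial of degree at most $2\lfloor\log k\rfloor+1$.
\end{thm}

\begin{proof}
We may assume $k\ge2$. Put $d=2\lfloor\log k\rfloor+1$ and take $\Gamma_x\subset\PP^d$ as in Proposition \ref{project}. Let $X$ be the blow-up of $\PP^d$ at $\Gamma_x$, with hyperplane class $H$ and total exceptional divisor $E$. As there are no heavy curves, $2H-E$ is nef. Since $K_X=-(d+1)H+(d-1)E$,
\[
dH-E=K_X+H+d(2H-E).
\]
Hence $H^1(X,dH-E)=0$, and $H^0(X,dH)\to H^0(E,\OO_E)=\C^k$ is onto. Pull the forms of degree $d$ back to $\C^N$.
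\end{proof}

A related bound for finite intersections of quadrics is part of the conjectures of Eisenbud, Green and Harris \cite{EGH}, for which see the recent preprint \cite{O}. We do not use it. The quadrics in the next section are only shown to contain no suitable curve through two of our points.

\section{Invariant functions of necklaces}\label{neck}

Fix $L\ge1$ and a primitive $L$-th root of unity $\zeta$. For $f:\Z/L\to\{0,1\}$ put $\hat f(j)=\sum_if(i)\zeta^{ij}$. A \emph{cycle} is a nonempty multiset in $\Z/L$ with sum zero. For each cycle $\jj$ the product,
\[
z_\jj(f)=\prod_{j\in\jj}\hat f(j),
\]
is invariant under rotation of $f$. Let $p(f)\in\C^N$ be the point whose coordinates are the $z_\jj(f)$ for all cycles with at most $48$ elements. We will show that these points have no heavy curve.

\begin{lem}\label{lift}
Let $K$ be an algebraically closed field, and let $\Lambda\subset\Z/L$ be a nonempty union of subgroups. Suppose that each cycle $(s_1,\dots,s_m)$ in $\Lambda$ with $m\le16$ is given a value $Z(s_1,\dots,s_m)\in K$. Assume that $Z$ is multiplicative under unions within this range and is nonzero for $m\le4$. Then there is $y:\Lambda\to K^*$ with,
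\begin{equation}\label{Zy}
Z(s_1,\dots,s_m)=y_{s_1}\cdots y_{s_m}\qquad(m\le4).
\end{equation}
\end{lem}

\begin{proof}
For $a,b$ in a subgroup $H\subset\Lambda$ put $c(a,b)=Z(a,b,-a-b)/Z(a+b,-a-b)$. If $a+b+e+d=0$ in $H$, multiplicativity gives,
\begin{equation}\label{cocycle}
c(a,b)\,c(a+b,e)=Z(a,b,e,d)/Z(-d,d).
\end{equation}
The right side is symmetric in $a,b,e$, so $c$ is a symmetric $2$-cocycle on $H$. As $K^*$ is divisible, $c$ has a trivialization, that is, a function $y$ with $c(a,b)=y_ay_b/y_{a+b}$. Necessarily $y_0=Z(0)$. The trivializations form a torsor under $\Hom(H,K^*)$. Hence any trivializations on the primary components of $H$ extend uniquely to one on $H$.

For each prime $p$, the $p$-subgroups of $\Z/L$ form a chain. Choose a trivialization on the largest one contained in $\Lambda$. These choices determine a trivialization on every subgroup $H\subset\Lambda$, and by uniqueness they agree on intersections. This defines $y$.

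Suppose first that the cycle lies in one subgroup $H\subset\Lambda$. For $m=2$, (\ref{Zy}) follows from $c(a,-a)=Z(a,-a)/Z(0)$. It then follows from the definition of $c$ for $m=3$, and from (\ref{cocycle}) for $m=4$.

In general we may append zeros and assume $m=4$. There are elements $a_{uv}=-a_{vu}\in\langle s_u\rangle\cap\langle s_v\rangle$ with $s_u=\sum_{v\ne u}a_{uv}$. It is enough to find them in each primary component. There one $\langle s_v\rangle$ contains the other three, and we take $a_{uv}=s_u$ for $u\ne v$, with zero for the pairs not involving $v$. Now,
\[
Z(s_1,\dots,s_4)\prod_{u<v}Z(a_{uv},a_{vu})=\prod_{u}Z\bigl(s_u,(-a_{uv})_{v\ne u}\bigr),
\]
since both sides are the value of $Z$ on the same cycle of $16$ elements. Each cycle here other than the first lies in one subgroup contained in $\Lambda$. This gives (\ref{Zy}).
\end{proof}

\begin{prop}\label{rigid}
Let $\mathcal F$ be a nonempty set of nonzero functions $\Z/L\to\{0,1\}$, and let $Y\subset\C^N$ be an irreducible variety containing $p(\mathcal F)$. Suppose that every polynomial of degree at most two that vanishes on $p(\mathcal F)$ vanishes on $Y$. Then the members of $\mathcal F$ are rotations of one another.
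\end{prop}

\begin{proof}
Regard the coordinates $z_\jj$ as elements of an algebraic closure $K$ of $\C(Y)$. Let $J$ be the union of the supports of the $\hat f$, $f\in\mathcal F$. By hypothesis, $z_\jj=0$ unless $\jj$ lies in $J$, and $z_{\mathbf i\cup\jj}=z_{\mathbf i}z_\jj$ when $\mathbf i\cup\jj$ has at most $48$ elements.

If $j$ and $j'$ generate the same subgroup, then $\hat f(j)$ and $\hat f(j')$ are Galois conjugates. So with each $j$, the set $J$ contains all generators of $\langle j\rangle$. For $j\in J$ we have $z_{j,-j}\ne0$, as $z_{j,-j}(f)=|\hat f(j)|^2$. For a cycle $\jj$ in $J$ with at most $12$ elements, $z_\jj z_{-\jj}=\prod_{j\in\jj}z_{j,-j}$, and so $z_\jj\ne0$.

Let $\Lambda=\bigcup_{j\in J}\langle j\rangle$. Every element of a finite cyclic group is a sum of two or three generators. This follows from the Chinese remainder theorem: modulo an odd prime power both numbers of summands are possible, and modulo a power of $2$ the parity decides. For each $s\in\Lambda$ we can therefore choose a multiset $t(s)$ of at most three elements of $J$ with sum $s$. We take $t(j)=\{j\}$ for $j\in J$. Apply Lemma \ref{lift} to,
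\[
Z(s_1,\dots,s_m)=z_{t(s_1)\cup\dots\cup t(s_m)} .
\]
Let $y$ be the resulting function. Put $u_j=y_j$ for $j\in J$ and $u_j=0$ otherwise.

We claim that for every $s\in\Z/L$,
\begin{equation}\label{boolean}
L\,u_s=\sum_{a+b=s}u_au_b .
\end{equation}
Both sides vanish unless $s\in J\cup(J+J)$. In that case choose a multiset $\mathbf m$ of one or two elements of $J$ with sum $-s$. Because $f^2=f$, the linear equation $L\,z_{s,\mathbf m}=\sum_{a+b=s}z_{a,b,\mathbf m}$ holds at every $p(f)$, and hence in $K$. Dividing by $\prod_{j\in\mathbf m}y_j$ gives (\ref{boolean}).

Equation (\ref{boolean}) says that $u=\hat f_0$ for a function $f_0:\Z/L\to K$ with $f_0^2=f_0$. So $f_0$ takes values in $\{0,1\}$, and $y_j\in\C$ for $j\in J$. For $s\in\Lambda$, formula (\ref{Zy}) for the cycle $\{s\}\cup(-t(s))$ gives $y_s=\prod_{j\in t(s)}y_j$. Thus all the coordinates $Z(s_1,\dots,s_m)$ with $m\le4$ are constant on $Y$.

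Let $f\in\mathcal F$ and put $\chi(s)=y_s^{-1}\prod_{j\in t(s)}\hat f(j)$. Evaluating these constant coordinates at $p(f)$ gives,
\[
\chi(a)\chi(-a)=1=\chi(a)\chi(b)\chi(-a-b),
\]
on each subgroup $H\subset\Lambda$. So $\chi$ is a character on each such $H$. For each prime, extend $\chi$ from the largest subgroup of prime power order in $\Lambda$ to the whole primary component of $\Z/L$. The product is a character of $\Z/L$ that agrees with $\chi$ on $\Lambda$. Then $\hat f=\chi\hat f_0$ everywhere, and $f$ is a rotation of $f_0$.
\end{proof}

For a sequence $g=(g_1,\dots,g_m)$ of positive integers with sum $L$, define,
\[
N_f(g)=\sum_{i\in\Z/L}f(i)\,f(i+g_1)\cdots f(i+g_1+\dots+g_{m-1}).
\]
Put $M(k)=96\lfloor\log k\rfloor+49$.

\begin{cor}\label{deck}
Let $f_1,\dots,f_k:\Z/L\to\{0,1\}$ be nonzero, no two being rotations of each other. Then the vectors $(N_{f_i}(g))_i$, where $g$ has at most $M(k)$ entries, span $\C^k$.
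\end{cor}

\begin{proof}
Proposition \ref{rigid} with $Y$ a point shows that the $p(f_i)$ are distinct. With $Y$ the affine part of a curve, it shows that they have no heavy curve. Fix $i$. Theorem \ref{interpolation} gives a polynomial $Q$ of degree at most $2\lfloor\log k\rfloor+1$ that is nonzero at $p(f_i)$ and zero at the other points. Then $P(f)=\hat f(0)\,Q(p(f))$ is nonzero at $f_i$ and zero at the other functions.

Now $P$ is a rotation invariant polynomial in the values of $f$, of degree at most $M(k)$ and without constant term. Use $f^2=f$ to make its monomials square free, and average over rotations. This writes $P$ as a linear combination of the $N_f(g)$.
\end{proof}

\section{Traces of necklaces}\label{traces}

A \emph{necklace} is a cyclic word $w$ in the letters $x_0,x_1$ that contains $x_1$. A necklace of length $L=|w|$ is the same as a nonzero function $f:\Z/L\to\{0,1\}$ up to rotation, and we write $N_w=N_f$.

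Let $R_n$ be the space of pairs of complex $n\times n$ matrices, and let $t_w:R_n\to\C$ be the trace of $w$. We have,
\begin{equation}\label{additive}
t_w(\rho\oplus\lambda\sigma)=t_w(\rho)+\lambda^{|w|}t_w(\sigma)\qquad(\lambda\in\C).
\end{equation}
Adding a zero block embeds $R_n$ in $R_{n+1}$ without changing any $t_w$. For $m\ge1$ define,
\[
T^m_w(a_1,\dots,a_m)=\sum_{g_1+\dots+g_m=|w|}N_w(g)\,a_1^{g_1}\cdots a_m^{g_m}.
\]

Let $A_1,\dots,A_m\subset\C$ be nonempty finite sets, indexed by $\Z/m$, and let $c_u\in\C^{A_u}$. We define two matrices whose rows and columns are indexed by the pairs $(u,a)$ with $a\in A_u$. The matrix $\Delta$ is diagonal, with entry $a$ at $(u,a)$. The matrix $B$ has entry $c_u(a)$ in row $(u-1,b)$ and column $(u,a)$, and its other entries are zero.

\begin{lem}\label{block}
For $\rho=(\Delta,(1+\varepsilon B)\Delta)$,
\[
t_w(\rho)=\tr\,\Delta^{|w|}+\varepsilon^m\sum_{a\in A_1\times\dots\times A_m}c_1(a_1)\cdots c_m(a_m)\,T^m_w(a)+O(\varepsilon^{m+1}).
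\]
\end{lem}

\begin{proof}
The coefficient of $\varepsilon^e$ is a sum over the sets of $e$ occurrences of $x_1$ in $w$. Such a set contributes $\tr(B\Delta^{g_1}\cdots B\Delta^{g_e})$, where the $g_u$ are its cyclic gaps. Since $B$ shifts $u$ by one, this trace vanishes for $0<e<m$. For $e=m$ it is the sum of $\prod_u\sum_{a\in A_u}c_u(a)a^{g_u}$ over the $m$ cyclic rotations of $g$. Finally, $N_w(g)$ counts the sets of $m$ occurrences with a chosen first element and gaps $g$.
\end{proof}

\begin{prop}\label{linear}
Let $w_1,\dots,w_k$ be distinct necklaces. The vectors $(T^m_{w_i}(a))_i$, with $m\le M(k)$ and $a\in\C^m$, span $\C^k$. The functions $t_{w_i}$ are linearly independent on $R_n$ for $n\ge M(k)$.
\end{prop}

\begin{proof}
The polynomial $T^m_w$ is homogeneous of degree $|w|$, so each length may be treated separately. The first statement is then Corollary \ref{deck}. The second follows from Lemma \ref{block}, with each $A_u$ a single point.
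\end{proof}

Taking a direct sum of $k$ such blocks would give algebraic independence in rank $O(k\log k)$. To remove the logarithm, we make one block contribute about $\log k$ dimensions.

\begin{lem}\label{gain}
Let $T:\C^m\to Q$ be a polynomial map whose values span the vector space $Q\ne0$. There are an integer $\delta\ge1+\log\dim Q$ and finite sets $A_u\subset\C$ with $\sum_u|A_u|=m+\delta-1$, such that the image of,
\[
\Phi_A:\prod_u\C^{A_u}\to Q,\qquad\Phi_A(c)=\sum_{a\in A_1\times\dots\times A_m}c_1(a_1)\cdots c_m(a_m)\,T(a),
\]
has dimension at least $\delta$.
\end{lem}

\begin{proof}
Fix a basis of $Q$ and let $K_0$ be generated by the coefficients of $T$. We consider only systems $A=(A_u)$ whose elements, taken all together, are algebraically independent over $K_0$. Let $V(A)$ be the span of $T(A_1\times\dots\times A_m)$. Its dimension depends only on the numbers $|A_u|$.

Suppose that for no $u$ does adding a point to $A_u$ enlarge $V(A)$. We claim that $V(A)=Q$. Add a new point to $A_1$ and delete an old one. The resulting system $A'$ has $V(A')\subset V(A)$, and the dimensions agree, so $V(A')=V(A)$. Our supposition depends only on the cardinalities, so it holds for $A'$. Repeat with $A_2,\dots,A_m$. We find that $T(b)\in V(A)$ for a point $b\in\C^m$ that is generic over $K_0(A)$. As $V(A)$ is defined over $K_0(A)$, it contains all values of $T$. This proves the claim.

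Start with $m$ single points, for which the image of $\Phi_A$ is a line. By the claim we can add points one at a time, enlarging $V(A)$ each time, until $V(A)=Q$. Say this takes $\delta-1$ steps. The closure of the image of $\Phi_A$ is irreducible and spans $V(A)$. So it grows strictly at each step, and its final dimension is at least $\delta$. Also $\dim Q\le\prod_u|A_u|\le2^{\delta-1}$.
\end{proof}

\begin{prop}\label{dominant}
There is an absolute constant $C_0$ such that, for distinct necklaces $w_1,\dots,w_k$ and $n\ge C_0k$, the map $t=(t_{w_1},\dots,t_{w_k}):R_n\to\C^k$ is dominant.
\end{prop}

\begin{proof}
Put $M=M(k)$. We choose pairs of matrices $\rho_1,\rho_2,\dots$ in turn. Let $U\subset\C^k$ be the sum of the images of $dt$ at the pairs chosen so far, and suppose that it has codimension $e>0$. By Proposition \ref{linear}, for some $m\le M$ the values of $(T^m_{w_i})_i$ span a subspace $Q\subset\C^k/U$ of dimension at least $e/M$. Take $A$ and $\delta$ from Lemma \ref{gain}, and take $c$ at which $d\Phi_A$ has rank at least $\delta$. Differentiate the formula of Lemma \ref{block} with respect to $c$. For small $\varepsilon\ne0$, this shows that $dt$ has rank at least $\delta$ modulo $U$ at a pair of size $m+\delta-1$. We take this as the next pair.

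The process ends with $U=\C^k$, and the numbers $\delta$ add up to at most $k$. While $e\ge M\sqrt k$ we have $\delta\ge\frac12\log(4k)$. After that at most $M\sqrt k$ steps remain. The direct sum of all the pairs therefore has size at most,
\[
k+M\Bigl(\frac{2k}{\log(4k)}+M\sqrt k\Bigr)=O(k).
\]
By (\ref{additive}), $dt$ is surjective at this direct sum.
\end{proof}

\section{Polynomials with few terms}\label{sparse}

Call a family $g_1,\dots,g_k$ \emph{admissible} if each $g_i$ is a combination, with nonzero coefficients, of the traces of one or two necklaces of the same length, and no necklace is used twice. That length is the degree of $g_i$. By Propositions \ref{linear} and \ref{dominant} there is an absolute constant $C_1\geq1$ such that:
\begin{enumerate}
\item[(L)] $g_1,\dots,g_k$ are linearly independent on $R_m$ when $m\ge C_1\log(2k)$;
\item[(D)] any $j$ of them define a dominant map $R_m\to\C^j$ when $m\ge C_1j$.
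\end{enumerate}
Fix an admissible family. For $I\subset\{1,\dots,k\}$ put,
\[
Y_n(I)=\{\rho\in R_n\mid g_i(\rho)=0\text{ for all }i\in I\}.
\]
These sets contain the zero pair, and they are closed under scaling and direct sums.

\begin{lem}\label{fibre}
If $m\ge C_1\log(2k)$ and $m\ge C_1|I|$, then $Y_{3m}(I)$ contains an irreducible variety $Z$ on which the $g_i$, $i\notin I$, are linearly independent.
\end{lem}

\begin{proof}
Let $G=(g_i)_{i\in I}:R_m\to\C^I$. By (D), the points at which $dG$ is onto map to a set containing a dense Zariski open subset of $\C^I$. So there are three such points with $G(\rho_1)+G(\rho_2)+G(\rho_3)=0$. The set of all triples satisfying this equation is smooth at $(\rho_1,\rho_2,\rho_3)$. Let $Z$ be its component through this point, embedded in $Y_{3m}(I)$ by direct sum.

Suppose that $h=\sum_{i\notin I}c_ig_i$ vanishes on $Z$. Differentiating, we get a linear form $\lambda$ on $\C^I$ with $dh=\lambda\circ dG$ at each of $\rho_1,\rho_2,\rho_3$. The same holds at all nearby triples of $Z$, and $\lambda$ is determined by the third member of the triple. Keep $\rho_3$ fixed. We can move $\rho_1$ freely in a small open set and adjust $\rho_2$ to stay in $Z$. Hence $d(h-\lambda\circ G)=0$ on an open subset of $R_m$. So $h-\lambda\circ G$ is constant, and it is zero at the origin. By (L), all $c_i$ vanish.
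\end{proof}

\begin{prop}\label{fewterms}
Let $P\ne0$ be a polynomial with at most $s$ monomials, and put $m=\lceil C_1\log(2sk)\rceil$. If $n\ge3m(2\lfloor\log s\rfloor+1)$, then $P(g_1,\dots,g_k)$ is not identically zero on $R_n$.
\end{prop}

\begin{proof}
We prove the following statement by induction on $h\geq0$. The proposition is the case $I=\emptyset$, $h=\lfloor\log s\rfloor$.

\emph{Let $|I|+h\le\log s$, and let $P\ne0$ be a polynomial in the variables $X_i$, $i\notin I$, with fewer than $2^{h+1}$ monomials. If $n\ge3m(2h+1)$, then $P(g)$ is not identically zero on $Y_n(I)$.}

Suppose that it is, and take $Z\subset Y_{3m}(I)$ from Lemma \ref{fibre}. Write $P=X^\alpha P_0$, where no variable divides $P_0$. As $Z$ is irreducible, it has a point $\sigma$ with $g_i(\sigma)\ne0$ for all $i\notin I$. Let $\rho\in Y_{n-3m}(I)$. By (\ref{additive}), $g^\alpha(\rho\oplus\lambda\sigma)$ is a nonzero polynomial in $\lambda$. Hence $P_0(g(\rho\oplus\lambda\sigma))=0$ for all $\lambda$. Setting $\lambda=0$, we see that $P_0(g)$ vanishes on $Y_{n-3m}(I)$. This is impossible if $P_0$ is constant, which settles the case $h=0$.

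Otherwise choose a variable $X_i$ occurring in $P_0$ for which the degree $a$ of $g_i$ is least. There are two cases.

Suppose that $X_i$ occurs in at least half of the monomials of $P_0$. Setting $X_i=0$ gives a nonzero polynomial with fewer than $2^h$ monomials that vanishes on $Y_{n-3m}(I\cup\{i\})$. This contradicts the inductive hypothesis.

Suppose instead that $X_i$ occurs in fewer than half of them. For $\rho\in Y_{n-6m}(I)$ and any $\sigma\in Z$ we have $P_0(g(\rho\oplus\lambda\sigma))=0$. By the choice of $a$, the coefficient of $\lambda^a$ in this equation is,
\[
\sum_{l\notin I,\ \deg g_l=a}g_l(\sigma)\,\frac{\partial P_0}{\partial X_l}(g(\rho))=0 .
\]
The $g_l$ are linearly independent on $Z$, so $\partial P_0/\partial X_i$ vanishes on $Y_{n-6m}(I)$. It is a nonzero polynomial with fewer than $2^h$ monomials, which again contradicts the inductive hypothesis.
\end{proof}

\section{Relations among Wilson loops}\label{main}

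We first pass from necklaces to free groups. Let $F$ be free on $a_1,\dots,a_r$ and put $a_{-i}=a_i^{-1}$. Choose $2r$ distinct lines $\ell_{\pm1},\dots,\ell_{\pm r}$ in $\C^2$, and let $\Pi_i$ be the projection onto $\ell_i$ along $\ell_{-i}$. Given $\tau\in\C^*$ and $2r$ independent matrices $U_{\pm1},\dots,U_{\pm r}\in\Gl(m,\C)$, put,
\begin{equation}\label{rep}
\rho_\tau(a_i)=\tau\,\Pi_i\otimes U_i+\tau^{-1}\,\Pi_{-i}\otimes U_{-i}^{-1}\qquad(i=\pm1,\dots,\pm r).
\end{equation}

\begin{lem}\label{leading}
Formula (\ref{rep}) defines a representation $F\to\Gl(2m,\C)$ whose determinant does not depend on $\tau$. For a nonempty cyclically reduced word $w=a_{i_1}\cdots a_{i_L}$,
\[
\tr\,\rho_\tau(w)=\tau^L\,\kappa_w\,\tr(U_{i_1}\cdots U_{i_L})+\text{lower powers of }\tau,
\]
with a constant $\kappa_w\ne0$.
\end{lem}

\begin{proof}
As $\Pi_i$ and $\Pi_{-i}$ are complementary projections, $\rho_\tau(a_i)$ and $\rho_\tau(a_{-i})$ are inverse to each other, and $\det\rho_\tau(a_i)=\det U_i/\det U_{-i}$. The expansion holds with $\kappa_w=\tr(\Pi_{i_1}\cdots\Pi_{i_L})$. Write $\Pi_i=v_i\otimes\phi_i$. Then $\kappa_w$ is the cyclic product of the numbers $\phi_{i_u}(v_{i_{u+1}})$, and $\phi_i(v_j)=0$ only for $j=-i$.
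\end{proof}

The leading coefficient is a polynomial in the $U_i$, so it is defined for singular matrices too. Number the $2r$ matrices $U_i$ from $1$ to $2r$, and replace the $j$-th of them by,
\begin{equation}\label{code}
x_0^2\,x_1^{\,j}\,x_0\,x_1^{\,2r+1-j}.
\end{equation}
These blocks have equal length. In a cyclic product of blocks, $x_0^2$ occurs only at the beginning of a block. Hence distinct cyclically reduced cyclic words become distinct necklaces.

\begin{thm}\label{main-thm}
There is an absolute constant $C$ with the following property. Let $\gamma_1,\dots,\gamma_k$ be distinct nontrivial free homotopy classes on a compact oriented surface, and let $G=\Gl(n,\C)$ or $\Sl(n,\C)$.
\begin{enumerate}
\item[(i)] If $n\ge C\log(2s)\log(2sk)$, then $f_{\gamma_1},\dots,f_{\gamma_k}$ satisfy no nonzero polynomial with at most $s$ monomials.
\item[(ii)] If $n\ge Ck$, then $(f_{\gamma_1},\dots,f_{\gamma_k}):\Hom(\pi,G)\to\C^k$ is surjective.
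\item[(iii)] If $n\ge C\log(2k)$, then $1,f_{\gamma_1},\dots,f_{\gamma_k}$ are linearly independent.
\end{enumerate}
\end{thm}

\begin{proof}
It is enough to treat $\Sl(n,\C)$. By Proposition \ref{free} we may replace $\pi$ by a free group $F$. Represent the $\gamma_i$ by cyclically reduced words $w_i$.

Suppose that $P\ne0$ and that $P(f_{\gamma_1},\dots,f_{\gamma_k})=0$ on $\Hom(F,\Sl(n,\C))$. Put $m=\lfloor(n-1)/2\rfloor$. Evaluate on the direct sum of $\rho_\tau$, $(\det\rho_\tau)^{-1}$ and a trivial representation. The last two summands do not depend on $\tau$. Give $X_i$ the weight $|w_i|$, and let $P^{top}\ne0$ be the sum of the terms of $P$ of greatest weight. Take the coefficient of the corresponding power of $\tau$. By Lemma \ref{leading} we get a polynomial identity in the $U_i$, which then holds for singular matrices as well. After the substitution (\ref{code}) it reads,
\[
P^{top}(g_1,\dots,g_k)=0\quad\text{on }R_m ,
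\]
for an admissible family $g_1,\dots,g_k$.

The polynomial $P^{top}$ has no more monomials than $P$, so (i) follows from Proposition \ref{fewterms}. If $P$ has degree one, then $P^{top}$ is a nonzero linear form, so (iii) follows from (L).

By (D), no such $P$ exists in rank $n_0=2\lceil C_1k\rceil+1$. So the image of $\Hom(F,\Sl(n_0,\C))$ in $\C^k$ contains a dense Zariski open set $\Omega$. Every point of $\C^k$ is a sum of two points of $\Omega$. Direct sums then give (ii) in rank $2n_0$. Adding a trivial summand only translates the image, so (ii) holds in all larger ranks.
\end{proof}

\begin{cor}\label{cor-sharp}
There is an absolute constant $c>0$ such that every relation in rank $n$ involves more than $cn$ loops and has size at least $e^{c\sqrt n}$. If $\pi\ne1$, both bounds are optimal up to the value of $c$.
\end{cor}

\begin{proof}
For a relation with $k$ loops and $s$ monomials, (ii) gives $n<Ck$, and (i) gives,
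\[
n<C\log(2s)\log(2sk)\le4C\log^2(k+s).
\]
Optimality is Example \ref{newton}.
\end{proof}

\section{Relations for unoriented strings}\label{unor}

Let $G$ be one of the groups $\mathrm O(p,q)$, $\mathrm O(n,\C)$, $\mathrm U(p,q)$, $\Sp(n,\R)$ and $\Sp(p,q)$ considered in \cite{G,AZ}. Regard it in the standard way as a group of complex $N\times N$ matrices, and put $f_\gamma(\rho)=\mathrm{Re}\,\tr\,\rho(\gamma)$. Then $f_\gamma=f_{\gamma^{-1}}$, so the Wilson loops are indexed by unoriented classes. The same bounds hold for them.

\begin{thm}
There is an absolute constant $C$ with the following property. Let $\gamma_1,\dots,\gamma_k$ be distinct nontrivial unoriented free homotopy classes on a compact oriented surface. Then parts (i) and (iii) of Theorem \ref{main-thm} hold for $G$, with $N$ in place of $n$. If $N\ge Ck$, the functions $f_{\gamma_i}$ are algebraically independent.
\end{thm}

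\begin{proof}
No nontrivial element of $\pi$ is conjugate to its inverse. Applying Proposition \ref{free} to the $2k$ classes $\gamma_i^{\pm1}$, we may replace $\pi$ by a free group $F$. We may also replace $\mathrm O(n,\C)$ by its subgroup $\mathrm O(n)$. Then on $G$,
\[
\mathrm{Re}\,\tr\,g=\tfrac12(\tr\,g+\tr\,g^{-1}).
\]
With $f_\gamma$ defined by the right side, a relation extends to the representations of $F$ in the complex Zariski closure of $G$.

This closure contains a complex special orthogonal or symplectic group of $N\times N$ matrices. For $m=\lfloor N/4\rfloor$ it therefore contains a copy of $\Gl(2m,\C)$, acting by the standard representation, its dual and a trivial summand. On $\rho_\tau$ the function $f_{\gamma_i}$ becomes $\tr\,\rho_\tau(w_i)+\tr\,\rho_\tau(w_i^{-1})$ plus a constant. By Lemma \ref{leading} and (\ref{code}), the leading coefficients form an admissible family, with two necklaces for each $i$. We conclude as before from Proposition \ref{fewterms}, (L) and (D).
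\end{proof}

\appendix

\section{Surface groups and free groups}\label{app}

The following fact is known; see Louder and Touikan \cite{LT} for more general results. We include a proof for completeness.

\begin{prop}\label{free}
Let $\gamma_1,\dots,\gamma_k$ be distinct nontrivial free homotopy classes on a compact oriented surface $S$. There is a homomorphism from $\pi$ to a free group of finite rank under which they remain distinct and nontrivial.
\end{prop}

\begin{proof}
If $S$ has boundary, then $\pi$ is free. For the torus a suitable map $\Z^2\to\Z$ will do. So let $S$ be closed of genus at least two. Write $S$ as the double of a compact planar surface $\Sigma$. The stable lamination of a pseudo-Anosov map crosses every closed geodesic. After moving the decomposition by a high power of such a map, we may thus assume that every $\gamma_i$ crosses $\partial\Sigma$ essentially.

Orient each circle of $\partial\Sigma$ and give it a base point. Each $\gamma=\gamma_i$ is a cyclic product $b_1b_2\cdots b_{2m}$ of paths between base points. These lie alternately in $\Sigma$ and in its mirror image, and none is homotopic into the boundary. Let $\varphi_q:S\to\Sigma$ be the $q$-th power of the twist along $\partial\Sigma$, followed by the folding map. Identifying the two halves,
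\[
\varphi_q(\gamma)=b_1c_1^{\,q}\,b_2c_2^{-q}\cdots b_{2m}c_{2m}^{-q},
\]
where $c_j$ is the boundary circle at the end of $b_j$.

Retract $\Sigma$ onto a graph. In the universal covering tree, the lifts of the boundary circles give oriented lines, and any two distinct ones overlap in a segment of bounded length. A lift of $\varphi_q(\gamma)$ runs along a sequence $(\ell_j)_{j\in\Z}$ of these lines. Consecutive lines are distinct and are joined by paths of bounded length, so the cancellation between them is bounded independently of $q$. For large $q$, the element $\varphi_q(\gamma)$ is therefore nontrivial. Its axis shares a segment of length at least $q-O(1)$ with each $\ell_j$, and only a bounded segment with any other boundary line. Thus the axis determines the sequence $(\ell_j)$ up to a shift. The direction in which it runs along $\ell_j$ determines the parity of $j$.

Suppose that $q$ is large and that $\varphi_q(\gamma)$ is conjugate to $\varphi_q(\gamma')$, where $\gamma'=b_1'\cdots b'_{2m'}$ is also one of the $\gamma_i$. Choose lifts with the same deck transformation. They run along the same sequence of lines, so $m=m'$ and the indices agree after an even shift. Both lifts travel $q$ periods along $\ell_j$ in the same direction. Hence their entry points and their exit points differ by the same number $p_j$ of periods, and $p_{j+2m}=p_j$. This gives $b_j'\simeq c_{j-1}^{-p_{j-1}}b_jc_j^{p_j}$, so $\gamma$ and $\gamma'$ are freely homotopic in $S$.
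\end{proof}

\begin{thebibliography}{DKW}

\bibitem[AZ]{AZ} H. Abbaspour and M. Zeinalian, \emph{String bracket and flat connections}, Algebr. Geom. Topol. 7 (2007).

\bibitem[AMR]{AMR} V. Arvind, P. Mukhopadhyay and S. Raja, \emph{Randomized polynomial time identity testing for noncommutative circuits}, arXiv:1606.00596.

\bibitem[CFP]{CFP} A. Cattaneo, J. Fr\"ohlich and B. Pedrini, \emph{Topological field theory interpretation of string topology}, Comm. Math. Phys. 240 (2003).

\bibitem[CS]{CS} M. Chas and D. Sullivan, \emph{String topology}, arXiv:math/9911159.

\bibitem[DK]{DK} D. Das and A. Kabiraj, \emph{Non-injectivity of the trace map for character varieties}, arXiv:2605.18649.

\bibitem[DKW]{DKW} J. Draisma, T. Kahle and F. Wiersig, \emph{No short polynomials vanish on bounded rank matrices}, arXiv:2112.11764.

\bibitem[EGH]{EGH} D. Eisenbud, M. Green and J. Harris, \emph{Cayley--Bacharach theorems and conjectures}, Bull. Amer. Math. Soc. 33 (1996).

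\bibitem[G]{G} W. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).

\bibitem[GM]{GM} F. A. Gr\"unbaum and C. C. Moore, \emph{The use of higher-order invariants in the determination of generalized Patterson cyclotomic sets}, Acta Cryst. A51 (1995).

\bibitem[H]{H} R. Horowitz, \emph{Characters of free groups represented in the two-dimensional special linear group}, Comm. Pure Appl. Math. 25 (1972).

\bibitem[LLM]{LLM} S. Lawton, L. Louder and D. B. McReynolds, \emph{Decision problems, complexity, traces, and representations}, Groups Geom. Dyn. 11 (2017), arXiv:1312.1261.

\bibitem[L]{L} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.

\bibitem[LT]{LT} L. Louder and N. Touikan, \emph{Magnus pairs in, and free conjugacy separability of, limit groups}, Geom. Dedicata 196 (2018).

\bibitem[O]{O} OpenAI, \emph{Commuting division-coefficient forms and the Artinian Eisenbud--Green--Harris conjecture}, preprint, 2026.

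\bibitem[Pe]{Pe} L. Pebody, \emph{The reconstructibility of finite abelian groups}, Combin. Probab. Comput. 13 (2004).

\bibitem[P]{P} C. Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. 19 (1976).

\bibitem[R]{R} Yu. P. Razmyslov, \emph{Trace identities of full matrix algebras over a field of characteristic zero}, Izv. Akad. Nauk SSSR Ser. Mat. 38 (1974).

\end{thebibliography}

\end{document}
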